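# Finite-time singularities for the two-dimensional Navier–Stokes equations with density-dependent viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the two-dimensional incompressible Navier–Stokes equations with density-dependent viscosity can break down in finite time, with no external force and with viscosity bounded above and below. For any two fluids of different viscosities and every sufficiently small $\alpha>0$, we construct a density patch with $C^{1,\alpha}$ boundary and a small smooth initial velocity such that the interface forms a corner and $\int\|\nabla u\|_\infty\,dt$ diverges. Vacuum is allowed. Thus, with variable viscosity, Lions's density patch question has a negative answer in the class $C^{1,\alpha}$. We also find the corner angle asymptotically, and the size of velocity needed up to a constant factor.

## 1. Introduction

### 1.1. The problem and the known results

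Consider
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)=\operatorname{div}(2\mu Du)-\nabla p,\qquad \operatorname{div}u=0, \tag{1.1}
$$
where $Du$ is the symmetric gradient and $\mu=\mu(\rho)>0$. Lions [L] constructed global weak solutions. As He, Li and Lü [HLL] emphasize, their regularity is open even in two dimensions. Lions also asked whether the boundary of a density patch keeps its regularity.

For **constant viscosity** in two dimensions the answer is yes, for large data. See Liao–Zhang [LZ], Gancedo–García-Juárez [GG1] for $C^{1,\alpha}$ boundaries with any $\alpha\in(0,1)$, and Danchin–Mucha [DM] for vacuum.

For **variable viscosity**, the known regularity theorems need a smallness condition.

- *Small velocity.* In [HLL], global strong solutions are obtained in $\mathbb R^3$ below a threshold that depends on $\|\nabla\mu(\rho_0)\|_{L^q}$. Saito–Shibata–Zhang [SSZ] and Liao–Zimmermann [LZi] allow large jumps of $\mu$.
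- *Small viscosity contrast.* See [De, AZ, PZ, GG2, PW]. The result closest to our setting is due to Gancedo, García-Juárez and Luna-Velasco [GGL]. Given a $C^{1,\alpha}$ patch in $\mathbb T^2$ with $0<\alpha<1$, possibly with vacuum, and $u_0\in H^s$ with $s>\alpha$, they prove that for small enough contrast the interface stays $C^{1,\alpha}$ and $\nabla u\in L^1_{\rm loc}L^\infty$.

Without smallness, global regularity is known for a modified system whose viscous term is $\nabla^\perp(\mu\operatorname{curl}u)$; see [YZZ]. For (1.1) the large-data problem is listed as open in [LZi, YZZ], and to my knowledge no singular solution has been constructed. The known splash singularities [CCFGG] and Stokes cusps [HR] concern one fluid with a free surface, so that the viscosity vanishes on one side.

### 1.2. The result

We work on $\mathbb T^2=(\mathbb R/100\mathbb Z)^2$; other sizes follow by scaling. Two fluids have densities $\rho_\pm\ge0$, not both zero, and viscosities $0<\mu_+<\mu_-$. They are transported by the flow and separated by a curve $\Gamma_t$. In (1.1), $\mu_\pm=\mu(\rho_\pm)$. The proof also covers $\rho_+=\rho_-$, the model with freely transported viscosity.

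A *weak solution* is a distributional solution with $\sqrt\rho\,u\in L^\infty L^2$ and $u\in L^2H^1$ that satisfies the energy inequality from time $0$. *Symmetric* means invariant under the reflection $x_1\mapsto-x_1$.

Fix a smooth, symmetric, contractible simple closed curve $\Gamma^\circ$ that meets $[-5,5]^2$ exactly in the segment $\{x_2=0\}$. The less viscous fluid lies above this segment, and either fluid may be the inner one. Fix an even $\chi_0\in C_c^\infty(-4,4)$ equal to $1$ on $[-3,3]$, and put
$$
\lambda=\frac2\pi\,\frac{\mu_--\mu_+}{\mu_-+\mu_+},\qquad \epsilon=\alpha^{2/3},\qquad K=\frac{2\lambda\epsilon}{\alpha}=2\lambda\alpha^{-1/3}.
$$
Let $\Gamma^\alpha$ be $\Gamma^\circ$ with the segment replaced by the graph
$$
x_2=\frac{\epsilon}{1+\alpha}|x_1|^{1+\alpha}\chi_0(x_1).
$$
This curve is $C^{1,\alpha}$, and smooth except at one point.

**Theorem 1.** *Let $T\in(0,1]$. There are a symmetric divergence-free field $w_0\in C^\infty(\mathbb T^2)$ and constants $\alpha_0,c,C>0$ such that the following holds for $0<\alpha\le\alpha_0$. For the data $\Gamma_0=\Gamma^\alpha$, $u_0=e^{-K}w_0$, there are a time $T_*\in(0,T)$ and a weak solution on $[0,T_*)$ with these properties.*

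**(a)** *For every $T'<T_*$ we have $\Gamma_t\in C([0,T'];C^{1,\alpha})$ and $\nabla u\in L^1(0,T';L^\infty)$. It is the only weak solution on $[0,T']$ with the latter property.*

**(b)** *We have $\sup_{t<T_*}\|u(t)\|_{H^1}\le Ce^{-K}$, but*
$$\int_0^{T_*}\|\nabla u(t)\|_\infty\,dt=\infty .$$

**(c)** *As $t\uparrow T_*$, $\Gamma_t$ converges to a simple Lipschitz curve that is locally $C^{1,1/2}$ away from one point. At that point it has a corner, in the following sense: nearby it is the graph of an even function $h_*$, and*
$$\Big|h_*'(x)-\frac{\alpha}{2\lambda}\Big|\le C\alpha^{5/4}\quad\text{for all sufficiently small }x>0 .$$

*The size $e^{-K}$ is sharp:*

**(d)** *If $\Gamma_0=\Gamma^\alpha$ and $u_0$ is symmetric and divergence-free with $\|u_0\|_{H^1}\le ce^{-K}$, then there is a global solution satisfying (a) for all $T'<\infty$.*

Consequently, for every pair of unequal viscosities, however close, global regularity fails in the class of [GGL]. No smallness condition on $u_0$ in any $C^k$ norm can restore it, if the condition depends only on $\rho_\pm$, $\mu_\pm$ and the Lipschitz character of the interface. Extending the solution independently of $x_3$ gives a singular solution on $\mathbb T^3$.

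The exponent $\alpha$ is small in terms of the contrast. The theorem does not decide the problem for $C^\infty$ interfaces or for continuous densities.

### 1.3. The mechanism

A notch in the more viscous fluid concentrates strain. Let $m(r)$ be the slope of the interface at distance $r$ from the symmetry axis. A compression rate $V$ imposed at scale one is felt at scale $r$ as
$$S(r)\approx V\exp\Big(2\lambda\int_r^1 m\,\frac{dy}y\Big).$$
Compression in turn steepens the notch: $\partial_tm\approx2Sm$. Eliminating $S$, with $m_0=\epsilon r^\alpha$, gives
$$
-r\partial_r\log m\approx-\alpha+2\lambda(m-m_0). \tag{1.2}
$$
The tangent at the tip exists only while the solution of (1.2) tends to $0$. A corner forms when it tends to the unstable equilibrium $\alpha/2\lambda$ instead. The rigorous version of (1.2) is (5.9).

The use of a small Hölder exponent to isolate a solvable model is due to Elgindi [E]. Extracting a logarithmically large hyperbolic strain follows Kiselev–Šverák [KS]. Lemma 5 is a differentiated, localized form of the boundary integral equation of Rallison–Acrivos [RA]. Section 2 uses Hoff's time-weighted estimates [Ho] and the Lagrangian approach to uniqueness of [DM].

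**Conventions.** We write $\|\cdot\|_q$ for the $L^q$ norm and $[\,\cdot\,]_\beta$ for the Hölder seminorm. Hölder norms and oscillations of $\nabla u$, $p$ and similar fields are taken separately in each phase. Pressures have mean zero. Unless stated otherwise, constants depend only on $\rho_\pm,\mu_\pm,\Gamma^\circ$ and the fixed cutoffs. In particular they do not depend on $\alpha$.

## 2. Local theory

### 2.1. The stationary problem

A symmetric curve $\Gamma$ is *$\kappa$-admissible* if it is the normal graph over $\Gamma^\circ$ of a function with $C^1$ norm at most $\kappa$. We fix a small $\kappa$ and then say simply *admissible*. Let $\tau$ be the unit tangent of $\Gamma$, and let the *tip* $P$ be its point over the origin.

We use two standard estimates for solutions $(w,p)\in H^1\times L^2$ of
$$
\operatorname{div}(2\mu Dw-pI+G)=F,\qquad \operatorname{div}w=g. \tag{2.1}
$$
First, uniformly over admissible curves,
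$$
\|(\nabla w,p)\|_q\le C\big(\|(G,g)\|_q+\|F\|_2\big),\qquad 2\le q\le8. \tag{2.2}
$$
Second, if the interface is a $C^{1,\beta}$ graph in a ball $B_2$, with $0<\beta\le\frac12$, then
$$
\|(\nabla w,p)\|_{C^\beta(B_1)}\le C\big(\|(\nabla w,p)\|_{L^2(B_2)}+\|(G,g)\|_{C^\beta(B_2)}+\|F\|_{L^4(B_2)}\big), \tag{2.3}
$$
where $C$ depends also on $\beta$ and on the $C^{1,\beta}$ norm of the graph.

For a flat interface these are the estimates of [DK] and [CD]; see also [CDX]. To obtain their strongly elliptic form, replace $2\mu Dw$ by $2\mu Dw-\mu_+(\nabla w)^T+\mu_+gI$. Flattening a graph $x_2=h(x_1)$ adds terms $O(h')(\nabla w,p)$ to $(G,g)$, and these are absorbed on small balls.

For $0<\alpha\le\frac12$, set
$$
\omega(x,y)=|x-y|^{1/2}\big(|x-P|+|y-P|\big)^{\alpha-1/2},\qquad [f]_\omega=\sup\frac{|f(x)-f(y)|}{\omega(x,y)}.
$$
This seminorm controls $[f]_\alpha$, and the tangent of $\Gamma^\alpha$ has $[\tau]_\omega<\infty$. Let $J_n$ be convolution with a radial mollifier $j_n$ at scale $1/n$.

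**Lemma 2.** *Let $\Gamma$ be admissible with $[\tau]_{\alpha/2}\le R$, and let $G=g=0$. For $b=w$, and for $b=J_nw$ uniformly in large $n$,*
$$
\|(\nabla w,p)\|_\infty+[\nabla b|_\Gamma]_{\alpha/2}\le C_{R,\alpha}\|F\|_4,\qquad [\nabla b|_\Gamma]_\omega\le C_{R,\alpha}(1+[\tau]_\omega)\|F\|_4 .
$$

*Proof.* For $b=w$ the first bound follows from (2.2) and (2.3). For small balls we also have
$$
[\nabla w,p]_{\beta,B_r}\le C_\beta\Big(r^{-\beta}\operatorname{osc}_{B_{2r}}(\nabla w,p)+[\tau]_{\beta,B_{2r}}\|(\nabla w,p)\|_\infty+\|F\|_4\Big). \tag{2.4}
$$
To see this, rescale to $r=1$. If $[\tau]_\beta>1$, apply (2.3) on balls of radius $[\tau]_\beta^{-1/\beta}$. Otherwise, in flattened coordinates, subtract the piecewise affine velocity and piecewise constant pressure given by the one-sided values at a point of $\Gamma$. This produces $(G,g)$ of size $C[\tau]_\beta\|(\nabla w,p)\|_\infty$ in $C^\beta$, and (2.3) applies.

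Use (2.4) first with $\beta=\alpha$ on balls of fixed radius. Then use it with $\beta=\frac12$ on balls whose radius is comparable to their distance from $P$. This bounds $[\nabla w]_\omega$ in each phase.

For $b=J_nw$, write $\Gamma$ locally as the graph of $h$ and put $f(x_1,x_2)=\nabla w(x_1,x_2+h(x_1))$. Then
$$
\nabla b(x,h(x))=\int j_n\Big(y_1,\ y_2+\int_0^{y_1}h'(x+s)\,ds\Big)f(x+y_1,y_2)\,dy .
$$
The increment between $x$ and $x'$ is therefore bounded by averages in $s$ of the increments of $f$ and of $\|f\|_\infty h'$ between $x+s$ and $x'+s$. Averages of $|x+s|^{\alpha-1/2}$ over intervals containing $s=0$ are at most $C|x|^{\alpha-1/2}$. Hence both moduli of continuity are preserved. ∎

### 2.2. Uniqueness

A dot denotes the material derivative, and $\mathsf T=2\mu Du-pI$.

**Lemma 3.** *Let $u\in L^\infty(0,T';H^1)$ be a weak solution with $\sqrt\rho\,\dot u\in L^2L^2$. Suppose that $t^{3/4}\|(\nabla u,p)\|_\infty$ and $t^{1/2}\|u\|_\infty$ are bounded, and that $\|u\|_\infty$ and $t^{1/2}\|\dot u\|_4$ lie in $L^2(0,T')$. Then every weak solution $\tilde u$ with the same data and $\nabla\tilde u\in L^1L^\infty$ equals $u$.*

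*Proof.* Here constants may depend on both solutions. Let $\mathcal X,\tilde{\mathcal X}$ be the two flows, and set
$$\Psi=\mathcal X\circ\tilde{\mathcal X}^{-1},\quad B=(\nabla\Psi)^{-1},\quad \hat u=u\circ\Psi,\quad \mathsf D=\partial_t+\tilde u\cdot\nabla .$$
Then $(\tilde\rho,\tilde\mu)=(\rho,\mu)\circ\Psi$, and Piola's identity gives
$$\operatorname{div}(B\hat u)=0,\qquad \tilde\rho\,\mathsf D\hat u=\operatorname{div}\big((\mathsf T\circ\Psi)B^T\big).$$
Let $\mathbb Q=\nabla\Delta^{-1}\operatorname{div}$ and $\zeta=\mathbb Q\hat u=\mathbb Q((I-B)\hat u)$. The field $w=\tilde u-\hat u+\zeta$ is divergence-free.

Put $d=\|\nabla(\tilde{\mathcal X}-\mathcal X)\|_2$. The chain rule gives
$$
\|I-B\|_2\lesssim d,\qquad \|\nabla\zeta\|_2\lesssim t^{-3/4}d,\qquad |d'|+\|\mathsf DB\|_2\lesssim\|\nabla w\|_2+t^{-3/4}d .
$$
Hence $d^2\lesssim t\mathcal Y$, where $\mathcal Y=\|\sqrt{\tilde\rho}\,w\|_2^2+\int_0^t\|\nabla w\|_2^2$.

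Test the equation for $\tilde u$ with $\hat u-\zeta$. This is justified by spatial mollification, since $\tilde u$ is Lipschitz. The energy inequality then gives
$$
\tfrac12\|\sqrt{\tilde\rho}\,w\|_2^2+\int_0^t\!\!\int2\tilde\mu|Dw|^2\le C\int_0^ts^{-3/4}d\,\|\nabla w\|_2\,ds+\int_0^t\!\!\int\tilde\rho\,\mathsf D\zeta\cdot w .
$$
Calderón's commutator estimate bounds $[\mathsf D,\mathbb Q]$ on $L^2$ by $C\|\nabla\tilde u\|_\infty$. Since $\mathbb Q$ is bounded on $L^2$ and $L^{4/3}$, the last spatial integral is at most
$$
C\big(\|\mathsf DB\|_2+\|\nabla\tilde u\|_\infty d\big)\|u\|_\infty\|\sqrt{\tilde\rho}\,w\|_2+Cd\,\|\dot u\|_4\|w\|_4 .
$$
Also $\|w\|_4\lesssim\|\sqrt{\tilde\rho}\,w\|_2+\|\nabla w\|_2$. Young's inequality now gives $\mathcal Y\le C\int_0^tk\mathcal Y$, with
$$k=t^{-1/2}+\|u\|_\infty^2+\|\nabla\tilde u\|_\infty+t\|\dot u\|_4^2\in L^1(0,T').$$
So $\mathcal Y=d=0$. ∎

### 2.3. Existence and continuation

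Let $z(a,t)$ be the Lagrangian parametrization of $\Gamma_t$.

**Proposition 4.** *There is $\eta_0>0$ with the following property. Let $\Gamma_0$ be $\frac\kappa2$-admissible with $[\tau]_\omega<\infty$. Let $u_0$ be symmetric and divergence-free with $\|u_0\|_{H^1}\le\eta\le\eta_0$. Then there are $T_*\in(0,\infty]$ and a symmetric weak solution on $[0,T_*)$, with admissible interfaces, such that:*

1. *On each $[0,T']\subset[0,T_*)$ the hypotheses of Lemma 3 hold, and $z_a$ is continuous in time in the norm $\|\cdot\|_\infty+[\,\cdot\,]_\omega$ on $\Gamma_0$.*
2. *We have $\|u(t)\|_{H^1}\le C\eta$. For every $t>0$, $\operatorname{div}\mathsf T=F$ with*
$$\|F(t)\|_4\le N(t):=C\eta\,t^{-3/4}e^{-ct}. \tag{2.5}$$
3. *If the curves $\Gamma_t$, $t<T_*$, are $\frac\kappa2$-admissible and $[\tau]_{\alpha/2}$ stays bounded, then $T_*=\infty$.*

*Proof.* **Approximation.** Put $b=J_nu$, and for now let the dot mean $\partial_t+b\cdot\nabla$. Solve
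$$\dot\rho=\dot\mu=0,\qquad \rho\dot u=\operatorname{div}\mathsf T,\qquad\operatorname{div}u=0,$$
with initial density $\rho_0+1/n$ and the other data unchanged. A global symmetric solution exists by the Galerkin and fixed-point argument of [L, Ch. 2].

For $t>0$, the pair $(u,p)$ composed with the flow $\mathcal X$ of $b$ is smooth in time with values in $H^1\times L^2$. Indeed, $(\nabla\mathcal X)^{-1}u\circ\mathcal X$ solves a parabolic equation on the fixed space of divergence-free $H^1$ fields. Its symmetric forms depend on time only through the spatially smooth map $\mathcal X$, which has one more time derivative than $u$. Thus the equation can be differentiated repeatedly in time. This justifies the computations below.

**Estimates while the interface is admissible.** Set
$$E_0=\|\nabla u\|_2,\quad E_1=\|\sqrt\rho\,\dot u\|_2,\quad E_2=\|\nabla\dot u\|_2,\quad E_3=\|\sqrt\rho\,\ddot u\|_2 .$$
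By (2.2), $\|(\nabla u,p)\|_8\lesssim E_1$. Since $(\nabla u)^{\cdot}=\nabla\dot u-\nabla u\nabla b$, testing with $\dot u$ gives
$$
\frac d{dt}\int\mu|Du|^2+E_1^2=-\int\mathsf T:\nabla u\nabla b\le CE_0E_1^2 .
$$
For small $\eta$, and because $E_0\lesssim E_1$, it follows that
$$E_0\lesssim\eta e^{-ct},\qquad \int E_1^2\,dt\lesssim\eta^2 .\tag{2.6}$$
Conservation of momentum then gives $\|u\|_{H^1}\lesssim\eta$.

The field $w=\dot u$ satisfies $\rho\dot w=\operatorname{div}\Sigma$ and $\operatorname{div}w=g$, where
$$
\Sigma=2\mu Dw-\dot pI+G,\quad G=-2\mu\operatorname{sym}(\nabla u\nabla b)-\mathsf T\nabla b^T,\quad g=\operatorname{tr}(\nabla u\nabla b).
$$
We have $\|(G,g)\|_4\lesssim E_1^2$ and $\|(G,g)\|_{4/3}\lesssim E_0E_1$. Hence (2.2) gives $\|(\nabla w,\dot p)\|_4\lesssim E_3+E_1^2$. Testing with $w$ yields
$$E_2^2\lesssim E_1(E_3+E_1^2). \tag{2.7}$$

Testing with $\dot w$ yields, for $\mathcal E=\int(\mu|Dw|^2+G:\nabla w)$,
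$$
\mathcal E'+E_3^2=\int\big(\dot G:\nabla w+\dot p\,\dot g-\Sigma:\nabla w\nabla b\big).
$$
The Friedrichs commutator estimate gives $\|(\nabla b)^{\cdot}\|_q\lesssim\|\nabla w\|_q+E_1^2$ for $q=2,4$. Therefore
$$\|\dot G\|_2\lesssim E_1(E_3+E_1^2),\qquad \|\dot g\|_{4/3}\lesssim E_1(E_2+E_1^2),$$
and
$$
\mathcal E'+\tfrac12E_3^2\lesssim E_1^2(E_2^2+E_1^4+E_1^2),\qquad cE_2^2-CE_1^4\le\mathcal E\le C(E_2^2+E_1^4). \tag{2.8}
$$

Start at any positive time, call it $t=0$, and work on an interval of length at most one. Let
$$Y_1=\sup tE_1^2,\qquad Y_2=\sup t^2E_2^2,\qquad Z^2=\int t^2E_3^2\,dt .$$
From $(tE_1^2)'\le E_1^2+2tE_1E_3$ we get $Y_1\lesssim\eta^2+\eta Z$. From (2.7) we get $\int tE_2^2\lesssim\eta Z+\eta Y_1$. Multiplying (2.8) by $t^2$ and integrating now gives
$$Y_2+Z^2\lesssim\eta^2+\eta Z+\eta^2(Y_2+Z^2).$$
Thus $Y_1+Y_2+\int tE_2^2\lesssim\eta^2$. Let the starting time tend to zero, and for $t>1$ apply the same argument on $[t-1,t]$ using (2.6).

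Since $\int\rho\dot u=0$, we have $\|\dot u\|_{H^1}\lesssim E_2$. Ladyzhenskaya's inequality in each phase gives
$$\|\rho\dot u\|_4\lesssim(E_1E_2)^{1/2}\lesssim \eta\, t^{-3/4}e^{-ct}.$$

**The interface and the limit.** Along particle paths, $\dot\tau=(\tau^\perp\cdot\nabla b\,\tau)\tau^\perp$, and distances change at relative rate at most $\|\nabla b\|_\infty$. The tip is a particle, by symmetry. So, while $[\tau]_{\alpha/2}\le R$, Lemma 2 gives
$$
\frac d{dt}[\tau]_{\alpha/2}\le C_{R,\alpha}N,\qquad \frac d{dt}[\tau]_\omega\le C_{R,\alpha}N(1+[\tau]_\omega), \tag{2.9}
$$
and the curve moves in $C^1$ with speed at most $C_{R,\alpha}(N+\eta)$.

Call $T'$ *good* if, for all large $n$ and all $t\le T'$, the approximate curves are admissible and $[\tau]_\omega$ is uniformly bounded. Small times are good by (2.9). Let $T_*$ be the supremum of the good times.

On a good interval the flows are uniformly bi-Lipschitz. For $t$ away from $0$, the fields $u\circ\mathcal X$ are bounded in $W^{1,\infty}$ and Lipschitz in time with values in $H^1$. A subsequence therefore converges to a weak solution satisfying all the bounds above. Lemma 3 applies to this limit, so the whole sequence converges. The continuity of $z_a$ follows from $\partial_tz_a=\nabla u(z)z_a$ and Lemma 2. This proves 1 and 2.

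For 3, suppose that $T_*<\infty$ and $[\tau]_{\alpha/2}\le R$ on $[0,T_*)$. At any good time $T'$ the approximate curves converge in $C^{1,\alpha/2}$. For large $n$ they are therefore $\frac34\kappa$-admissible with $[\tau]_{\alpha/2}\le R+1$. By (2.9), $T'+s$ is good for some $s>0$ independent of $T'$. This contradicts the definition of $T_*$. ∎

## 3. The strain near the tip

In this section time is fixed. Let $\Gamma$ be an admissible $C^{1,\alpha}$ curve, and let $(u,p)$ be a symmetric solution of
$$\operatorname{div}(2\mu Du-pI)=F,\qquad\operatorname{div}u=0,\qquad\|F\|_4\le N.$$
Move the tip to the origin and write $\Gamma$ nearby as $x_2=h(x_1)$, with $m=h'$. Fix a radial $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_{3/2}$. Define
$$
v(x)=\chi(x,h(x))\,\frac d{dx}u(x,h(x))=:\binom{-A(x)}{Q(x)} .
$$
The function $A$ is even, while $Q$ and $m$ are odd. Put
$$
s(x,y)=\frac{h(x)-h(y)}{x-y},\qquad W(s)=\frac1{(1+s^2)^2}\begin{pmatrix}1&s\\ s&s^2\end{pmatrix}.
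$$

**Lemma 5.** *There is a matrix field $U$ with $\|U\|_{C^{1/2}(B_3)}\le CN$ and $U(0)=\operatorname{diag}(-V,V)$ for some $V\in\mathbb R$, such that for $|x|\le2$,*
$$
v(x)=U(x,h(x))\binom1{m(x)}+\lambda\int\frac{m(x)-s}{x-y}\,W(s)\,v(y)\,dy. \tag{3.1}
$$
*Moreover, with $\mathbb P$ the Leray projector on $\mathbb R^2$,*
$$
U(0)=\frac2{\mu_++\mu_-}\nabla\Delta^{-1}\mathbb P(\chi F)(0)+O\big(\|(\nabla u,p)\|_2\big). \tag{3.2}
$$

*Proof.* Identify vectors with complex numbers. Incompressibility says that $\partial u$ is imaginary. Set $e=\mu\bar\partial u$ and $\Phi=p/2-\mu\partial u$. The momentum equation reads $4\partial e-2\bar\partial p=F$. Since $u$ is continuous across $\Gamma$,
$$
\nu:=\partial(\mu\bar\partial u)-\bar\partial(\mu\partial u)=ik\,\frac{d}{dx}u(x,h(x))\,dx\big|_\Gamma,\qquad k=\frac{\mu_--\mu_+}2 .
$$
Therefore
$$\bar\partial\Phi=\nu-F/4,\qquad \partial e=\bar\partial\operatorname{Re}\Phi+F/4 .$$

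Multiply $\Phi$ and $e$ by $\chi$ and invert $\bar\partial$ and $\partial$ on the plane. With $Z$ the evaluation point minus $y+ih(y)$, we obtain
$$
\chi\mu\,\partial u=-\frac{ik}{2\pi}\int\Big(\frac vZ+\frac{\bar v}{\bar Z}\Big)dy+R_1,\qquad \chi\mu\,\bar\partial u=\frac{ik}{2\pi}\int\Big(\frac v{\bar Z}+\frac{Z\bar v}{\bar Z^2}\Big)dy+R_2 .
$$
Here $R_1$ is imaginary. Both $R_1$ and $R_2$ are convolutions of kernels homogeneous of degree $-1$ with $\chi F$ and with $\nabla\chi$ times $(\mu\nabla u,p)$. By (2.2) they are $O(N)$ in $W^{1,4}(B_3)\subset C^{1/2}(B_3)$.

Let $t=1+im(x)$. The derivative of $u$ along the graph is $t\,\partial u+\bar t\,\bar\partial u$ from either side. Add the two one-sided limits. The kernels are odd, so the Plemelj jump terms cancel, and
$$
(\mu_++\mu_-)v(x)=2(R_1t+R_2\bar t)+\frac{2k}\pi\int\operatorname{Im}\Big(\frac tZ\Big)\Big(v+\frac Z{\bar Z}\bar v\Big)dy .
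$$
Now $Z=(x-y)(1+is)$, so $\operatorname{Im}(t/Z)=\frac{m(x)-s}{(x-y)(1+s^2)}$. Also $v+(Z/\bar Z)\bar v$ is twice the orthogonal projection of $v$ on the line through $(1,s)$. This is (3.1).

The matrix $U$ is trace-free because $R_1$ is imaginary, and $U(0)$ is diagonal by symmetry. Finally, the part of $(R_1,R_2)$ coming from $\chi F$ is the gradient of the Stokes solution with unit viscosity. The remaining sources vanish near $0$. This gives (3.2). ∎

**Lemma 6.** *Let $I=[\frac18,8]$, $m\in C^{1/2}(I)$ and $g\in C^{1/2}(I\times I)$. Then*
$$\Big\|\int_I\frac{m(x)-s(x,y)}{x-y}\,g(x,y)\,dy\Big\|_{C^{1/2}[1/4,\,4]}\le C\|m\|_{C^{1/2}}\|g\|_{C^{1/2}} .$$

*Proof.* Normalize both norms to one. The contribution of $g(x,x)$ is handled by the identity
$$\frac{m(x)-s}{x-y}=\frac{m(x)-m(y)}{x-y}-\partial_ys$$
and the interior Hölder bound for the Hilbert transform.

The remaining numerator is $\Pi(x,y)=(m(x)-s)(g(x,y)-g(x,x))$. It satisfies $|\Pi|\lesssim|x-y|$. If $d=|x-x'|$ and $|x-y|\ge2d$, then $|\Pi(x,y)-\Pi(x',y)|\lesssim d^{1/2}|x-y|^{1/2}$. Splitting the integral at $|x-y|=2d$ bounds its increment by $Cd^{1/2}$. ∎

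Now assume that, for a small $\theta>0$ and all $x,y\in(0,2]$,
$$
0<m(x)\le\theta,\qquad \Big|\log\frac{m(x)}{m(y)}\Big|\le\theta\,\Big|\log\frac xy\Big|^{1/2}\quad\text{if }\Big|\log\frac xy\Big|\le1. \tag{H}
$$
For $0<r\le2$, let $I_r=[r/4,4r]\cap(0,2]$ and $\|f\|_{(r)}=\sup_{I_r}|f|+r^{1/2}[f]_{1/2,I_r}$. With $s_0(y)=h(y)/y$, define the *strain at scale $r$* and the *logarithmic gain* by
$$
S(r)=V+2\lambda\int_r^2 s_0\,\frac{A-s_0Q}{(1+s_0^2)^2}\,\frac{dy}y,\qquad \Lambda(r)=2\lambda\int_r^2m\,\frac{dy}y .
$$
Finally, let $d(y,r)=\max(y/r,r/y)$ and
$$H(r)=N+\sup_{0<y\le2}\|v\|_{(y)}\,d(y,r)^{-1/4}.$$
This is finite by the boundedness of $(\nabla u,p)$ and the rescaled estimate (2.3). By definition, $H(y)\le H(r)\,d(y,r)^{1/4}$.

**Proposition 7.** *Under (H), with $\theta$ small, $H(r)\asymp|S(r)|+N$, and*
$$
\|A-S(r)\|_{(r)}+\Big|\frac1r\int_0^rA-S(r)\Big|\le C\big(m(r)H(r)+Nr^{1/2}\big), \tag{3.3}
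$$
$$
\|Q-S(r)\,m\|_{(r)}\le C\big(m(r)^2H(r)+Nr^{1/2}\big), \tag{3.4}
$$
$$
-rS'(r)=2\lambda m(r)\big(S(r)+O(\theta H(r)+Nr^{1/2})\big). \tag{3.5}
$$
*Consequently,*
$$
|S(r)|\le C(\|\nabla u\|_\infty+N),\qquad |S(r)|\le CNe^{(1+C\theta)\Lambda(r)}. \tag{3.6}
$$
*If $V\ge c_0N$ with $0<c_0\le1$, and $\theta/c_0$ is small, then*
$$
S(r)\ge\tfrac12Ve^{(1-C\theta/c_0)\Lambda(r)}. \tag{3.7}
$$

*Proof.* Hypothesis (H) gives $|\log(m(y)/m(r))|\le\theta(1+\log d(y,r))$. It follows that $\|m\|_{(r)}\lesssim m(r)$ and $s_0=m\,(1+O(\theta))$. Extend $m$ by constants and $v$ by zero outside $[-2,2]$.

We estimate (3.1) for $x\in I_r$. Call a vector an *error* if, in the norm $\|\cdot\|_{(r)}$, its first component is $O(m(r)H(r))$ and its second is $O(m(r)^2H(r))$. Note that the second row of $W(s)$ is $s$ times the first.

*The range $r/8\le y\le8r$* contributes an error, by Lemma 6 after rescaling.

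*The range $-8r\le y\le r/8$* also contributes an error. Indeed, there $|x-y|\ge r/8$, $\|s(\cdot,y)\|_{(r)}\lesssim m(r)$ and $\int|v|\,dy\lesssim rH(r)$.

*In the range $|y|>8r$*, put $\bar m=m(r)(|y|/r)^\theta$. The identity
$$s(x,y)-s_0(y)=\frac{h(x)-xs_0(y)}{x-y}$$
gives $\|s(\cdot,y)-s_0(y)\|_{(r)}\lesssim\bar mr/|y|$. Hence the kernel in (3.1) differs from
$$\frac{s_0(y)-m(x)}{y}\,W(s_0(y))$$
by $O(\bar mr/y^2)$ in the first row and $O(\bar m^2r/y^2)$ in the second. Since $|v(y)|\le H(r)(|y|/r)^{1/4}$, this difference contributes an error.

Write $W(s_0)v=-\Theta\binom1{s_0}$, where $\Theta=(A-s_0Q)(1+s_0^2)^{-2}$ is even. Since $s_0$ is odd,
$$
\int_{|y|>8r}\frac{s_0-m(x)}y\,W(s_0)v\,dy=2\binom{-1}{m(x)}\int_{8r}^\infty s_0\Theta\,\frac{dy}y .
$$
Changing the lower limit from $8r$ to $r$ costs another error. The first term of (3.1) equals $V\binom{-1}{m(x)}+O(Nr^{1/2})$. This proves (3.4) and the bound on the first term of (3.3).

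These two bounds give $\|v\|_{(y)}\le C(|S(y)|+N)+C\theta H(y)$. The definition of $S$ gives
$$|S(y)-S(r)|\le C\Big|\int_r^ymH\,\frac{dy'}{y'}\Big|\le C\theta H(r)\,d(y,r)^{1/4}.$$
Therefore $H(r)\le C(|S(r)|+N)+C\theta H(r)$, and we absorb the last term. The reverse inequality, and the first bound in (3.6), follow by comparing $S(r)$ with $A(r)$.

For $y<r$ we have $m(y)H(y)\lesssim m(r)H(r)(r/y)^{1/2}$, and so
$$|A(y)-S(r)|\lesssim m(r)H(r)(r/y)^{1/2}+Nr^{1/2}.$$
Averaging over $(0,r)$ completes (3.3). Differentiating the definition of $S$ gives (3.5).

Since $S(2)=V=O(N)$, Gronwall's inequality gives the second bound in (3.6). As long as $S\ge V/2\ge c_0N/2$, equation (3.5) reads
$$-r(\log S)'=2\lambda m\big(1+O((\theta+r^{1/2})/c_0)\big).$$
Since $\int_0^2mr^{-1/2}dr\lesssim\theta$, integration and a continuity argument give (3.7). ∎

## 4. A flow that compresses the tip

Let $\rho^\circ,\mu^\circ$ be the coefficients associated with $\Gamma^\circ$.

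**Lemma 8.** *There are $\gamma\ge0$ and a symmetric, divergence-free, Lipschitz, piecewise $C^{1,1/2}$ field $\varphi$ such that, for some pressure $p$,*
$$\operatorname{div}(2\mu^\circ D\varphi)-\nabla p=-\gamma\rho^\circ\varphi,\qquad\partial_1\varphi_1(0)=-1 .$$

*Proof.* Let $\mathcal V$ be the space of symmetric divergence-free $H^1$ fields, with the equivalent inner product
$$\langle w,\phi\rangle=\int(2\mu^\circ Dw:D\phi+\rho^\circ w\cdot\phi).$$
Define $\mathcal K$ by $\langle\mathcal Kf,\phi\rangle=\int\rho^\circ f\cdot\phi$. This operator is compact and self-adjoint, with $0\le\mathcal K\le1$. The field $\mathcal Kf$ solves the Stokes system with $F=\rho^\circ(\mathcal Kf-f)$. By (2.2) and (2.3), the functional $\mathcal L(f)=\partial_1(\mathcal Kf)_1(0)$ is continuous on $\mathcal V$.

We show that $\mathcal L\neq0$. Take $0\ne\psi\in C_c^\infty$, odd in $x_1$, with $x_1\psi\ge0$, supported in an open half-plane $\{\pm x_2>0\}$ for which $\rho_\pm>0$. Put $f_r=r^{-1}(\nabla^\perp\psi)(\cdot/r)$.

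As $r\to0$ we have $\|f_r\|_{4/3}\to0$. Thus $\mathcal Kf_r\to0$ in $H^1$ and its pressure tends to $0$ in $L^2$. The interface is flat in $B_2$, so the integral in (3.1) vanishes. By (3.2), $\mathcal L(f_r)$ converges to a nonzero multiple of
$$\partial_1\partial_2\Delta^{-1}\psi(0)=-\frac1\pi\int\frac{x_1x_2}{|x|^4}\,\psi\,dx\ne0 .$$

Hence $\mathcal L$ is nonzero on some eigenvector of $\mathcal K$. Its eigenvalue must be positive, so we may write it as $(1+\gamma)^{-1}$. Normalizing this eigenvector gives $\varphi$. ∎

## 5. Proof of Theorem 1

Set
$$\theta=\alpha^{1/2},\qquad L=\alpha^{-1/4},\qquad\eta=Me^{-K},\qquad u_0=\eta\,\varphi_\delta,$$
where $\varphi_\delta$ is smooth, symmetric and divergence-free with $\|\varphi_\delta-\varphi\|_{H^1}\le\delta\le1$. Thus $w_0=M\varphi_\delta$.

We will choose $M$, then a time $t_0>0$, then $\delta$, and finally $\alpha$ small. The constants $c,C$ do not depend on these choices. As $\alpha\to0$,
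$$\alpha\ll\epsilon\ll\theta,\qquad\theta K\to0,\qquad\theta L^2=1,$$
and $\eta$ is smaller than every power of $\alpha$. Take the solution and the time $T_*$ of Proposition 4. We may assume $\int_0^\infty N/\epsilon\,dt\le\alpha^3$.

Parametrize $\Gamma_0$ so that $a=x_1$ on its graph part. Let $X(a,t)$ be the first coordinate of $z(a,t)$. For $0<a\le1$, put
$$
\hat m(a,t)=m(X(a,t),t),\qquad\hat S(a,t)=S(X(a,t),t),\qquad m_0=\epsilon a^\alpha,\qquad\xi=Ka^\alpha=\frac{2\lambda m_0}\alpha .
$$

We make the following bootstrap assumptions on an interval $[0,t_1]$ with $t_1<\min(T,T_*)$.

- **(B1)** $\|z(\cdot,t)-z(\cdot,0)\|_{C^{1,1/2}}\le\theta$ on the labels outside $(-\frac14,\frac14)$.
- **(B2)** Hypothesis (H) holds.
- **(B3)** $|\log(aX_a/X)|\le\theta$ for $0<a\le1$.
- **(B4)** $\int_0^{\min(t,t_0)}|\hat S(a,t')|\,dt'\le e^{-\xi}$ for $0<a\le1$.

They hold strictly at $t=0$. They place $\Gamma_t$ within $C\theta$ of $\Gamma^\circ$ in $C^1$, so $\Gamma_t$ is $\frac\kappa2$-admissible.

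### Step 1. Away from the tip

By (B1) and (B2), $\Gamma_t$ is uniformly $C^{1,1/2}$ outside the ball of radius $\frac18$ about the tip. By (2.2) and (2.3), $\nabla u$ is $O(N)$ in $C^{1/2}$ outside the ball of radius $\frac15$. Also $\|u\|_\infty\lesssim N+|\int\rho_0u_0|$. Integrating in time, we find that **(B1) holds with $C\eta$ in place of $\theta$**.

In particular $m(1,t)\ge\epsilon/2$. Then (H) gives $m(r,t)\ge c\epsilon r^\theta$, so
$$Nr^{1/2}/m(r,t)\le CN/\epsilon. \tag{5.1}$$

### Step 2. Equations along particles

For $0<a\le1$ we have $\partial_tz_a=X_a\,v(X)$, and $u_1$ vanishes on the axis. Hence
$$\partial_t\log X_a=-A,\qquad\partial_t\log X=-\frac1X\int_0^XA,\qquad\partial_t\log\hat m=A+\frac Qm .$$
Let $\mathcal R=\hat m|\hat S|+N/\epsilon$. Proposition 7 and (5.1) give
$$
\partial_t\log\hat m=2\hat S+O(\mathcal R),\quad\partial_t\log X=-\hat S+O(\mathcal R),\quad\partial_t\log\frac{aX_a}X=O(\mathcal R). \tag{5.2}
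$$
For $a,a'\le1$ with $|\log(a/a')|\le\frac54$, the Hölder parts of (3.3) and (3.4), together with (B3), give
$$
\Big|\partial_t\log\frac{\hat m(a')}{\hat m(a)}\Big|\le C\mathcal R(a)\,\Big|\log\frac a{a'}\Big|^{1/2}. \tag{5.3}
$$

Next take $a'=ae^{-L}$. By (B3), the interval $[X(a'),X(a)]$ has logarithmic length $L(1+O(\theta))$. On this interval, (H) and (3.5) give
$$m=\hat m(a)\big(1+O(\theta L)\big),\qquad S=\hat S(a)+O\big(\theta L(|\hat S(a)|+N)\big).$$
In particular $\mathcal R(a')\lesssim\mathcal R(a)$. Integrating (3.5) over the interval and using $\theta L^2=1$, we get
$$\hat S(a')-\hat S(a)=2\lambda L\,\hat m(a)\hat S(a)+O(\mathcal R(a)).$$
By (5.2), $\partial_t\hat m=2\hat m\hat S+O(\theta\mathcal R)$. Therefore
$$
\partial_t\log\frac{\hat m(ae^{-L})}{\hat m(a)}=2\lambda L\,\partial_t\hat m(a)+O(\mathcal R(a)). \tag{5.4}
$$

### Step 3. The initial layer $t\le t_0$

By (B4) and (5.2),
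$$|\log(\hat m/m_0)|\le3e^{-\xi}+\theta. \tag{5.5}$$
Since $d\xi=2\lambda m_0\,da/a$, assumptions (B1)–(B3) give, at all times,
$$
\Lambda(X(a,t))=O(\theta)+\int_\xi^K\frac{\hat m}{m_0}\,\big(1+O(\theta)\big)\,d\xi' . \tag{5.6}
$$
With (5.5) and $\theta K\le1$, this equals $K-\xi+O(1)$ for $t\le t_0$. By (3.6) and (2.5),
$$|\hat S|\le CNe^{K-\xi}\le CMt^{-3/4}e^{-ct}e^{-\xi}.$$
Choose $t_0\le T/2$ so that $Mt_0^{1/4}$ is sufficiently small. Then **(B4) holds with $\frac12e^{-\xi}$ on the right**.

### Step 4. The tip is compressed for $t\ge t_0$

Let $\bar u=e^{-\gamma t}\varphi$ and $w=u/\eta-\bar u$. By Lemma 8,
$$
\frac12\frac d{dt}\int\rho|w|^2+\int2\mu|Dw|^2=-\int\big[2(\mu-\mu^\circ)D\bar u:Dw+(\rho-\rho^\circ)\bar u_t\cdot w+\rho(u\cdot\nabla\bar u)\cdot w\big].
$$
The coefficients differ on a set of area $O(\theta)$. Moreover $\bar u$ is Lipschitz, $\|w\|_{H^1}\le C$ and $\|u\|_2\le C\eta$. Hence
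$$\|\sqrt\rho\,w\|_2^2\le C(\delta^2+\theta^{1/2})\qquad\text{for }t\le1 .$$
For $t\ge t_0$, (2.2) and (2.5) give $\|w\|_{C^{1/2}}\le C(t_0)$. Interpolating in a phase of positive density,
$$\|w\|_{L^\infty(\Gamma_t)}\le C(t_0)(\delta^2+\theta^{1/2})^{1/6}.$$

Fix a small $r>0$. For $\alpha$ small in terms of $r$, (3.3) and (3.5) give
$$V=\frac1r\int_0^rA+O(Nr^{1/2}).$$
Here $-\int_0^rA$ is the value of $u_1$ at the point of the graph with abscissa $r$. Since $\varphi_1(r,0)=-r+O(r^{3/2})$,
$$
|V/\eta-e^{-\gamma t}|\le Ct_0^{-3/4}r^{1/2}+C(t_0)\,r^{-1}(\delta^2+\theta^{1/2})^{1/6}.
$$
Choose $r$, then $\delta$, then $\alpha$ small. We obtain $V\ge\frac12e^{-\gamma}\eta$ for $t_0\le t\le t_1$.

So (3.7) applies with $c_0=ct_0^{3/4}$, and in particular $\hat S>0$. By (5.2), $\partial_t\log\hat m\ge\hat S-CN/\epsilon$. Together with (5.5), this gives
$$\log(\hat m/m_0)\ge-3e^{-\xi}-2\theta+\int_{t_0}^t\hat S\,dt' .$$
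Then (5.6) gives $\Lambda(X)\ge K-\xi-C$. Since $\theta K/c_0\to0$, (3.7) yields $\hat S\ge cMe^{-\xi}$. Therefore
$$
\log(\hat m/m_0)\ge-4+cMe^{-\xi}(t-t_0),\qquad t\ge t_0 . \tag{5.7}
$$

We can now control the accumulated error. Integrating $\partial_t\hat m\ge\hat m\hat S-C\theta N/\epsilon$ gives $\int_{t_0}^t\hat m\hat S\le\hat m(t)+\alpha^3$. On the initial layer, $\int\hat m|\hat S|\le Cm_0$ by (B4) and (5.5). Also $m_0\le C\hat m$ at all times, by (5.5) and (5.7). Thus, for all $t\le t_1$,
$$
\int_0^t\mathcal R(a,t')\,dt'\le C\big(\hat m(a,t)+\alpha^3\big). \tag{5.8}
$$
This bound holds however large the total strain $\int\hat S$ becomes.

### Step 5. The slope stays small

Let $q=2\lambda\hat m/\alpha$, so that $q(a,0)=\xi$. Integrate (5.4) in time and use (5.8). For $\ell=C/L$, with a suitable $C$, we obtain
$$
\Big|\frac1{\alpha L}\log\frac{q(ae^{-L},t)}{q(a,t)}-\big(q(a,t)-\xi-1\big)\Big|\le\ell\,\big(q(a,t)+1\big). \tag{5.9}
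$$
We may assume $\ell\le\frac18$.

Suppose that $q(a,t)\ge(1+4\ell)(1+\xi)$ at some label. Then (5.9) gives $q(ae^{-L},t)\ge q(a,t)$. Since $\xi$ is smaller at $ae^{-L}$, the supposition holds there too. By induction $q(ae^{-kL},t)\ge1$ for all $k$. This is impossible, because $\Gamma_t$ is $C^1$ with horizontal tangent at the tip. Hence
$$
q(a,t)\le(1+4\ell)(1+\xi). \tag{5.10}
$$

In particular $\hat m\le C\epsilon$, and (5.8) gives $\int_0^t\mathcal R\le C\epsilon$. Integrate (5.3) and the last equation of (5.2), and use Step 1 for pairs of labels $\ge\frac14$. We find that **(B2) and (B3) hold with $C\epsilon$ in place of $\theta$**. Moreover $\hat m\ge cm_0$.

All the bootstrap assumptions have been strictly improved. By Proposition 4(1), and because the slope vanishes at the tip, $\hat m/m_0$ is continuous in time in the scale-invariant $C^{1/2}$ norms, uniformly over scales. The same holds for $aX_a/X$ in $L^\infty$. The quantity in (B4) is continuous by (3.6). Therefore (B1)–(B4) and their consequences hold on all of $[0,\min(T,T_*))$.

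### Step 6. Breakdown

Take the label with $\xi=1$. There $\hat m/m_0=q\le4$ by (5.10). Comparing with (5.7), every $t<\min(T,T_*)$ satisfies $t\le t_0+C_1/M$, where $C_1$ is independent of $M,t_0,\delta,\alpha$. We choose $M=4C_1/T$. Then $T_*\le\frac34T$. Part (a), and the $H^1$ bound in (b), follow from Proposition 4 and Lemma 3.

We claim that
$$
\sup_{0<a\le1}\int_0^{T_*}|\hat S(a,t)|\,dt=\infty. \tag{5.11}
$$
Otherwise (5.2) gives $\hat m\le C'a^\alpha$ and $X\ge a/C'$ on $[0,T_*)$, for some constant $C'$. Then $m(x,t)x^{-\alpha}$ is bounded. With (H) and Step 1, this bounds $[\tau]_\alpha$, contradicting Proposition 4(3).

By the first bound in (3.6), (5.11) proves (b).

### Step 7. The corner

For fixed $a>0$, (B2) and (B3) give $\Lambda(X(a,t))\le C(1+|\log a|)$. So $\hat S$ is bounded near $T_*$, locally uniformly in $a>0$. By (5.2), the functions $X$, $X_a$ and $\hat m$ have positive limits as $t\uparrow T_*$, locally uniformly on $(0,1]$. By (B3), $X(a,T_*)\to0$ as $a\to0$.

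The velocity is bounded near $T_*$, so the curves converge uniformly. By Step 1 and (H), the limit is a simple Lipschitz curve, locally $C^{1,1/2}$ away from the tip. Near the tip it is the graph of an even function $h_*$ with $h_*'(X(a,T_*))=\hat m(a,T_*)$.

Suppose that $q(a,T_*)<1-4\ell$ for some $a\in(0,1]$. Then the same inequality holds on an interval $[t_2,T_*)$. By (5.9) and induction,
$$q(ae^{-kL},t)\le e^{-2k\ell\alpha L}\qquad(k\ge0,\ t_2\le t<T_*).$$
By (H), the slopes between consecutive labels $ae^{-kL}$ are comparable. So $\Lambda(r)$ is bounded uniformly in $r>0$ and $t\in[t_2,T_*)$. By (3.6) and part (a), this contradicts (5.11).

Together with (5.10), we have shown that
$$
1-4\ell\le\frac{2\lambda}\alpha\,h_*'(X(a,T_*))\le(1+4\ell)(1+Ka^\alpha),\qquad0<a\le1 .
$$
Since $\ell=C\alpha^{1/4}$, taking $a$ small proves (c).

### Step 8. Sharpness

Let $u_0$ be symmetric and divergence-free with $\|u_0\|_{H^1}\le Me^{-K}$, where $M$ is now a small constant. After a vertical Galilean transformation we may assume $\int\rho_0u_0=0$.

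Run the bootstrap on $[0,T_*)$ with $t_0=\infty$. Step 1 holds for all time, because $N\in L^1(0,\infty)$. Step 3 gives $\int_0^t|\hat S|\le CMe^{-\xi}$, which improves (B4) for small $M$. Step 4 is not needed, since (5.8) follows from (B4) and (5.5). Step 5 closes the bootstrap as before.

The supremum in (5.11) is now at most $1$. The argument of Step 6 therefore bounds $[\tau]_\alpha$, and Proposition 4(3) gives $T_*=\infty$. This proves (d). ∎
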